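\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,bm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\bm{a}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bj}{\bm{j}}
\newcommand{\bJ}{\bm{J}}
\newcommand{\bk}{\bm{k}}
\newcommand{\bl}{\bm{l}}
\newcommand{\bp}{\bm{p}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bbeta}{\bm{\beta}}
\newcommand{\btheta}{\bm{\theta}}
\newcommand{\bxi}{\bm{\xi}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
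\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\newtheorem{prob}[defn]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Affine subspaces without monotonicity]{Khintchine-Jarn\'{i}k type theorems for affine subspaces without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all affine subspaces of $\R^n$ on which the convergence half of Khintchine's theorem holds for arbitrary, not necessarily monotonic, approximation functions. The criterion is the convergence of one explicit series, and no boundary case is left over. Under the same condition we prove the divergence half, as an asymptotic formula with moving targets, for every subspace of dimension at least $n/2+1$. We also prove both halves for almost every direction in each dimension greater than one, and show that no line satisfies both. Exact criteria are obtained for a range of Hausdorff measures and for extremality along arbitrary sets of denominators. The main tools are a form of Dirichlet's theorem which uses few denominators, and a mean value estimate.
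\end{abstract}
\maketitle

\tableofcontents

\section{Diophantine exponents and restricted denominators}

\subsection{Khintchine's theorem and exponents of matrices}

We write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the corresponding distance to the integer lattice. Bold letters denote row vectors, and we abbreviate $A\bj^{\mathrm T}$ to $A\bj$. Given a function $\psi:\N\to\R_{\ge0}$ and a sequence of targets $\Theta=(\btheta_q)_{q\in\N}$ in $\R^n$, put
$$
\cS_n(\psi,\Theta):=\{\by\in\R^n:\|q\by-\btheta_q\|<\psi(q)\text{ for infinitely many }q\in\N\}.
$$
When all targets are $\bm0$ we write $\cS_n(\psi)$.

For monotonic $\psi$, Khintchine's theorem says that $\cS_n(\psi)$ is null or full according as $\sum\psi(q)^n$ converges or diverges. Duffin and Schaeffer \cite{DS41} showed that monotonicity is needed when $n=1$, while Gallagher \cite{Gal65} removed it for all $n\ge2$. With a fixed nonzero target it was removed by Ennola \cite{Enn67} for $n\ge3$, and recently by Allen, Hauke-Treuer and Ram\'irez \cite{AHR} for $n=2$. This generality is what allows the denominators to be restricted to an arbitrary set.

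Our subject is the analogue of Gallagher's theorem on an affine subspace of dimension $d\ge1$ and codimension $m=n-d\ge1$. After a permutation of coordinates such a subspace has the form
\begin{equation}\label{Param}
\cL=\{\by(\bx):\bx\in\R^d\},\qquad \by(\bx):=(\bx,\bbeta+\bx A'),\qquad A:=\begin{pmatrix}\bbeta\\A'\end{pmatrix}.
\end{equation}
Here $A'\in\R^{d\times m}$ gives the direction of $\cL$ and $\bbeta\in\R^m$ its position. This notation is fixed throughout.

\begin{defn}
If $X$ is a real matrix with $m$ columns, its \emph{diophantine exponent} $\omega(X)$ is the supremum of those $\omega$ for which $\|X\bj\|<|\bj|^{-\omega}$ has infinitely many solutions $\bj\in\Z^m$.
\end{defn}

We always have $\omega(A)\le\omega(A')$, and $\omega(A')=m/d$ for almost all $A'$.

\subsection{Extremality along a set of denominators}

For an infinite set $\cQ\subseteq\N$, let $\nu(\cQ)\in[0,1]$ be the infimum of those $\nu$ with $\sum_{q\in\cQ}q^{-\nu}<\infty$. By Gallagher's theorem, $\nu(\cQ)/n$ is the exponent to which a typical point of $\R^n$ can be approximated with denominators in $\cQ$.

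\begin{defn}
We call $\cL$ \emph{$\cQ$-extremal} if, for each $\tau>\nu(\cQ)/n$, almost every $\by\in\cL$ satisfies $\|q\by\|<q^{-\tau}$ for only finitely many $q\in\cQ$.
\end{defn}

The case $\cQ=\N$ is ordinary extremality. Answering a question of Kleinbock \cite{Kle03,Kle08}, Huang \cite[Theorem 1.1]{Hua24} proved that
\begin{equation}\label{HuangExtremal}
\cL\text{ is extremal}\iff\omega(A)\le n;
\end{equation}
he also records an unpublished proof by Simmons. Once the denominators may be chosen freely, the position of $\cL$ ceases to matter.

\begin{thm}\label{Extremal}
The subspace $\cL$ is $\cQ$-extremal for every infinite set $\cQ\subseteq\N$ if and only if $\omega(A')\le n$.
\end{thm}

The new part is the necessity of the condition, as its sufficiency follows quickly from \cite{Hua24}. Our main results, Theorems \ref{Conv} and \ref{Main} below, concern the finer Khintchine theory, where an exponent is no longer enough to state the answer.

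\section{Strong Khintchine-Jarn\'{i}k type theorems}

\subsection{Strong Khintchine type subspaces}

\begin{defn}
We say that $\cL$ is of \emph{strong Khintchine type for convergence} if $\cS_n(\psi)\cap\cL$ is null in $\cL$ for every $\psi$ with $\sum\psi(q)^n<\infty$. It is of \emph{strong Khintchine type for divergence} if this set is full in $\cL$ for every $\psi$ with $\sum\psi(q)^n=\infty$, and of \emph{strong Khintchine type} if both properties hold. The word ``strong'' is omitted when only non-increasing $\psi$ are considered.
\end{defn}

The same definitions apply to manifolds. Nondegenerate manifolds are of Khintchine type \cite{Ber12,BY23,BD}, and under curvature hypotheses they are known to be of strong Khintchine type for convergence, see for instance \cite{BVVZ17,Sim18}. For affine subspaces, Huang \cite[Theorem 2.1]{Hua24} showed that $\cL$ is of Khintchine type if $\omega(A)<n$ and is not if $\omega(A)>n$.

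Much less is known without monotonicity. Improving on \cite{HL21}, Huang \cite[Theorem 2.3]{Hua24} proved that $\omega(A')<n$ implies strong Khintchine type for convergence, and asked what happens when $\omega(A')>n$ \cite[Remark 2.6]{Hua24}. Jiang \cite{Jia} has just shown that the property fails when $A'=0$. As for divergence, Ram\'irez \cite[\S2.2]{Ram15} noted that it fails for coordinate hyperplanes with an irrational fixed coordinate. As far as we are aware, no proper affine subspace was known to be of strong Khintchine type.

\subsubsection{The convergence half}
The relevant quantity is the series
$$
\Sigma(A'):=\sum_{\bj\in\Z^m\setminus\{\bm0\}}\frac1{|\bj|^n\,\|A'\bj\|},
$$
with the convention $1/0=\infty$.

\begin{thm}\label{Conv}
For every affine subspace \eqref{Param},
$$
\cL\text{ is of strong Khintchine type for convergence}\iff\Sigma(A')<\infty.
$$
If $\Sigma(A')=\infty$, there is a function $\psi$ with $\sum\psi(q)^n<\infty$ for which $\cS_n(\psi)\cap\cL$ is full in $\cL$.
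\end{thm}

\begin{rem}\label{Threshold}
The series diverges unless $|\bj|^n\|A'\bj\|\to\infty$, and in particular whenever $\omega(A')>n$. This answers Huang's question and contains Jiang's result. In the other direction, Lemma \ref{Sparse}(b) below, applied to dyadic ranges with $m<\sigma<n$, shows that the series converges if
$$
\|A'\bj\|\gg|\bj|^{-n}(\log 2|\bj|)^{1+\eps}\qquad(\bj\ne\bm0).
$$
This covers all $A'$ with $\omega(A')<n$, hence almost all $A'$. By \cite{BDV01}, both behaviors occur among the matrices with $\omega(A')=n$.
\end{rem}

\subsubsection{The full dichotomy}

\begin{thm}\label{Main}
Let $\cL$ be given by \eqref{Param}.
\begin{enumerate}[(a)]
\item If $d\ge m+2$, then $\cL$ is of strong Khintchine type if and only if $\Sigma(A')<\infty$.
\item If $d\ge2$, there is a null set $\cE\subset\R^{d\times m}$ such that $\cL$ is of strong Khintchine type for all $A'\notin\cE$ and all $\bbeta$.
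\item If $d=1$, then $\cL$ is not of strong Khintchine type.
\end{enumerate}
\end{thm}

For example, part (a) classifies the hyperplanes of $\R^n$, $n\ge4$, on which Gallagher's theorem holds. Parts (b) and (c) say that for a typical subspace, monotonicity can be dropped from Huang's theorem exactly when $d\ge2$, whatever the ambient dimension. The one case we do not decide is that of a null set of directions when $2\le d\le m+1$; see Problem \ref{Gap}.

The divergence assertions in (a) and (b) hold in the following stronger form.

\begin{thm}\label{Asymp}
Suppose that
\begin{equation}\label{Hyp}
d\ge m+2\text{ and }\Sigma(A')<\infty,\qquad\text{or}\qquad d\ge2\text{ and }A'\notin\cE.
\end{equation}
Let $\psi:\N\to[0,\frac12]$ satisfy $\sum\psi(q)^n=\infty$, and let $\Theta$ be any sequence of targets. Then for almost every $\by\in\cL$,
$$
\#\{q\le X:\|q\by-\btheta_q\|<\psi(q)\}\sim\sum_{q\le X}(2\psi(q))^n\qquad(X\to\infty).
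$$
\end{thm}

For these subspaces this also gives the Lebesgue measure case of the inhomogeneous divergence theorem asked for in \cite[Problem 5.7]{Hua24}. On lines, the Duffin-Schaeffer phenomenon persists in every ambient dimension.

\begin{thm}\label{Lines}
Let $d=1$, and suppose that $\|A'\bj\|\ne0$ for all nonzero $\bj\in\Z^m$. Then there is a function $\psi$ with $\sum\psi(q)^n=\infty$ for which $\cS_n(\psi)\cap\cL$ is null in $\cL$.
\end{thm}

Theorem \ref{Main} follows from Theorems \ref{Conv}, \ref{Asymp} and \ref{Lines}. Indeed, replacing $\psi$ by $\min\{\psi,\frac12\}$ preserves divergence, the set $\cE$ will contain all $A'$ with $\Sigma(A')=\infty$, and the lines excluded from Theorem \ref{Lines} have $\Sigma(A')=\infty$.

\subsection{Strong Jarn\'{i}k type subspaces}

Theorem \ref{Conv} is the case $s=d$ of a statement about the Hausdorff measures $\cH^s$. For $0<s\le d$ put
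$$
\Sigma_s(A'):=\sum_{\bj\in\Z^m\setminus\{\bm0\}}\frac1{|\bj|^{m+s}\,\|A'\bj\|^{d+1-s}},
$$
and consider the condition
\begin{equation}\label{JSum}
\sum_{q=1}^\infty\psi(q)^{m+s}q^{d-s}<\infty.
\end{equation}

\begin{thm}\label{Jarnik}
Let $\cL$ be given by \eqref{Param}, and let $0<s\le d$.
\begin{enumerate}[(a)]
\item If $\Sigma_s(A')<\infty$, then $\cH^s(\cS_n(\psi,\Theta)\cap\cL)=0$ for every $\Theta$ and every $\psi$ satisfying \eqref{JSum}.
\item If $\Sigma_s(A')=\infty$ and $s>\frac{dm}{m+1}$, then there is a function $\psi$ satisfying \eqref{JSum} such that $\cH^s(\cS_n(\psi)\cap B)=\cH^s(B)$ for every ball $B$ in $\cL$.
\end{enumerate}
\end{thm}

For denominators in $\N$, the sufficient condition in \cite[Theorem 2.8]{Hua24} reads $\omega(A')<\frac{m+s}{d+1-s}$. Part (b) shows that this exponent is optimal in the stated range of $s$.

\begin{rem}\label{SmallS}
Part (b) needs some restriction on $s$. Let $A'=0$, let $\inf_q q^{1/m}\|q\bbeta\|>0$, and let $0<s\le\frac{(d-1)m}{m+1}$. Then \eqref{JSum} forces $\psi(q)=o(q^{-1/m})$, so $\cS_n(\psi)\cap\cL$ is empty although $\Sigma_s(A')=\infty$.
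\end{rem}

\section{Rational points with prescribed denominators}

\subsection{Main counting results}

For $\bk=(\bp,\bj)\in\Z^d\times\Z^m$ let
$$
\lambda(\bk):=\bp+\bj A'^{\,\mathrm T}\in\R^d .
$$
The map $\lambda$ is linear, and
\begin{equation}\label{Phase}
\bk\cdot\by(\bx)=\bj\cdot\bbeta+\lambda(\bk)\cdot\bx,\qquad \min_{\bp\in\Z^d}|\lambda(\bp,\bj)|=\|A'\bj\|.
\end{equation}
We also put
$$
D(H,\eta):=\#\{\bj\in\Z^m:|\bj|\le H,\ \|A'\bj\|\le\eta\},
$$
where $\bj=\bm0$ is counted. Balls $B(\bx,r)$ are closed and taken in the supremum norm, $\mu$ is Lebesgue measure on $\R^d$, and $e(t)=e^{2\pi it}$. Implied constants may always depend on $n$, $A$ and fixed exponents such as $s$.

The first result is a variant of \cite[Theorem 3.1(b)]{Hua24} which retains the individual vectors $\bj$.

\begin{thm}\label{Upper}
For $X\ge1$, $\delta>0$ and $\btheta\in\R^m$,
$$
\#\{\ba\in\Z^d:|\ba|\le X,\ \|\ba A'+\btheta\|\le\delta\}\ll\delta^mX^dD(\delta^{-1},X^{-1}).
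$$
\end{thm}

By Minkowski's theorem, if $Q\delta^m\rho^d=1$ and $\delta,\rho<1$, then for each $\bx$ the system
\begin{equation}\label{System}
|q\bx-\ba|\le\rho,\qquad\|q\bbeta+\ba A'\|\le\delta
\end{equation}
has an integer solution with $1\le q\le Q$. The next result shows that near a good approximation to $A'$, a small fraction of these $\delta^{-m}\rho^{-d}$ denominators is enough.

\begin{thm}\label{Thin}
Let $R\ge1$ and $0<\eps<1$. Let $\bj\in\Z^m$ be nonzero, put $H=|\bj|$, and let $\eta>0$ satisfy $\|A'\bj\|\le\eta$. If $H^m\eta$ is small enough in terms of $n,R,\eps$, then there are $Q\le1/\eta$, $\delta,\rho\in(0,1)$ and $S\subseteq\N\cap[1,Q]$ such that
\begin{enumerate}[(i)]
\item $Q\asymp1/\eta$, $\delta\asymp1/H$ and $\rho^d\asymp H^m\eta$, with constants depending only on $n,R,\eps$;
\item $Q\delta^m\rho^d\le1$ and $(\#S)\,\delta^m\rho^d\le\eps$;
\item for each $\bx\in[-R,R]^d$ the system \eqref{System} has a solution $(q,\ba)\in S\times\Z^d$.
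\end{enumerate}
\end{thm}

The divergence theory rests on a mean value estimate. Call a pair $(q,N)$ of positive integers \emph{admissible} if $N$ is a power of two and
\begin{equation}\label{Adm}
N^{n-\frac12}\le q,\qquad |\lambda(\bk)|>1/q\quad\text{for all }\bk\in\Z^n\text{ with }0<|\bk|\le N.
\end{equation}

\begin{thm}\label{Mean}
Assume \eqref{Hyp}. Let $\cQ\subset\N$ be finite, let $(q,N_q)$ be admissible for each $q\in\cQ$, and let $c_q(\bk)$ be complex numbers with $|c_q(\bk)|\le N_q^{-n}$. Then for every unit cube $U\subset\R^d$,
$$
\int_U\Bigl|\sum_{q\in\cQ}\ \sum_{0<|\bk|\le N_q}c_q(\bk)\,e\bigl(q\lambda(\bk)\cdot\bx\bigr)\Bigr|^2d\bx\ll1+\sum_{q\in\cQ}N_q^{-n}.
$$
\end{thm}

Fourier expansion followed by a second moment bound is a familiar route to non-monotonic theorems, see for instance \cite{Yu19}. The difficulty on $\cL$ is that the frequencies $q\lambda(\bk)$ are not integer vectors, so near coincidences have to be counted along with exact ones.

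\subsection{The upper bound and the covering theorem}

\subsubsection{Two preliminary lemmata}

\begin{lem}\label{Sparse}
Let $\sigma>m$, $H\ge1$ and $\eta>0$, and suppose that
\begin{equation}\label{Record}
|\bj|^\sigma\|A'\bj\|\ge H^\sigma\eta\quad\text{for all }\bj\in\Z^m\text{ with }0<|\bj|\le H.
\end{equation}
\begin{enumerate}[(a)]
\item For $C\ge1$ and $\zeta\ge\eta$ we have $D(CH,\zeta)\ll C^m(\zeta/\eta)^{m/\sigma}$.
\item For fixed $u>m/\sigma$ we have $\sum_{0<|\bj|\le H}\|A'\bj\|^{-u}\ll\eta^{-u}$.
\end{enumerate}
\end{lem}

\begin{proof}
The difference $\bj$ of two distinct vectors counted by $D(CH,\zeta)$ satisfies $\|A'\bj\|\le2\zeta$. Either $|\bj|>H$ or \eqref{Record} applies, and in both cases $|\bj|\ge H(\eta/2\zeta)^{1/\sigma}$. Packing gives (a). In (b) every $\|A'\bj\|$ is at least $\eta$, so by (a) the sum is $\ll\sum_{i\ge0}(2^i\eta)^{-u}2^{im/\sigma}\ll\eta^{-u}$.
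\end{proof}

The second lemma is a form of a classical observation of Vinogradov.

\begin{lem}\label{Vino}
Let $b\in\R$, $Q>0$ and $0<\tau<\frac12$. There is an integer $1\le r\le1/\tau$ such that
$$
\#\{q\in\N:q\le Q,\ \|qb\|\le\tau\}\le3\tau Q+6/\|rb\|.
$$
\end{lem}

\begin{proof}
By Dirichlet's theorem choose $r\le1/\tau$ with $\zeta:=\|rb\|\le\tau$. We may assume $\zeta>0$. As $q\le Q$ runs through a residue class modulo $r$, the numbers $qb$ agree modulo $1$ with a real progression of step $\pm\zeta$ and diameter at most $Q\zeta/r$. This progression meets at most $Q\zeta/r+2$ of the intervals $[z-\tau,z+\tau]$ with $z\in\Z$, and has at most $3\tau/\zeta$ terms in each. The $r$ classes together contribute at most $3\tau Q+6r\tau/\zeta$.
\end{proof}

\subsubsection{Proof of Theorem \ref{Upper}}\label{Weight}
Fix a Schwartz function $g\ge0$ on $\R$ such that $g\ge1$ on $[-1,1]$ and $\widehat g$ is supported in $[-1,1]$. In any number of variables write $G(\bx)=\prod_ig(x_i)$. By Poisson summation, the quantity to be estimated is at most
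$$
\sum_{(\ba,\bb)\in\Z^d\times\Z^m}G\Bigl(\frac{\ba}X\Bigr)G\Bigl(\frac{\ba A'+\btheta-\bb}\delta\Bigr)
\le\delta^mX^d\sum_{(\bp,\bj)\in\Z^d\times\Z^m}\bigl|\widehat G\bigl(X\lambda(\bp,\bj)\bigr)\widehat G(-\delta\bj)\bigr|.
$$
A nonzero term on the right has $|\bj|\le\delta^{-1}$ and $|\lambda(\bp,\bj)|\le X^{-1}\le1$. There are at most $3^dD(\delta^{-1},X^{-1})$ such terms. \qed

\subsubsection{Proof of Theorem \ref{Thin}}
We first try to keep only the denominators for which $\|q\,\bj\cdot\bbeta\|$ is small, in the spirit of Jiang's construction \cite{Jia}. If this saves nothing, then $\cL$ is close to a rational hyperplane, and the saving comes from that hyperplane. Put
$$
c=m+2(d+1)R,\qquad\kappa=\frac{\eps}{6c^m},\qquad\tau=c\kappa\le\frac\eps6 .
$$
For $(q,\ba,\bb)\in\Z^{1+d+m}$ write $\bxi=q\bbeta+\ba A'-\bb$. The $n+1$ linear forms given by $q$, $q\bx-\ba$ and $\bxi$ have determinant $\pm1$. Each of the two choices of parameters below satisfies (i), so that $\rho<1$ once $H^m\eta$ is small.

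First let $Q=\kappa/\eta$ and $\delta=\kappa/H$, and define $\rho$ by $Q\delta^m\rho^d=1$. For $\bx\in[-R,R]^d$, Minkowski's theorem gives a nonzero integer point with $0\le q\le Q$, $|q\bx-\ba|\le\rho$ and $|\bxi|\le\delta$. Since $\rho,\delta<1$ we have $q\ge1$, and so $|\ba|\le2Rq$. Taking the scalar product of $\bxi$ with $\bj$, we get
$$
\|q\,\bj\cdot\bbeta\|\le mH\delta+d|\ba|\eta\le\tau .
$$
Hence (iii) holds for $S=\{q\le Q:\|q\,\bj\cdot\bbeta\|\le\tau\}$, and if $\#S\le\eps Q$ we are done.

Suppose that $\#S>\eps Q$. Then Lemma \ref{Vino} gives $1\le r\le1/\tau$ with
$$
\|r\,\bj\cdot\bbeta\|<\frac{12}{\eps Q}=\frac{12\eta}{\eps\kappa}=:\eta'.
$$
The vector $\bJ=r\bj$ also has $\|A'\bJ\|\le\eta/\tau\le\eta'$, so that $\|A\bJ\|\le\eta'$. We now redefine the parameters by
$$
Q=\kappa/\eta',\qquad\delta=\tau/|\bJ|,\qquad Q\delta^m\rho^d=2c^m\kappa=\eps/3,\qquad S=\N\cap[1,Q].
$$
Then (i) and (ii) hold. To prove (iii), choose $i$ with $|J_i|=|\bJ|$ and consider the inequalities
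$$
|q|\le Q,\qquad|q\bx-\ba|\le\rho,\qquad|\xi_i|\le\frac1{2|\bJ|},\qquad|\xi_v|\le\frac{\kappa}{|\bJ|}\quad(v\ne i).
$$
The product of the $n+1$ bounds is $1$. As before there is an integer solution with $q\ge1$ and $|\ba|\le2Rq$. It satisfies
$$
\|\bxi\cdot\bJ\|\le(d+1)\,2RQ\,\eta'=2(d+1)R\kappa\le\tfrac16,\qquad|\bxi\cdot\bJ|\le\tfrac12+(m-1)\kappa\le\tfrac23 .
$$
The integer nearest to $\bxi\cdot\bJ$ is therefore $0$. It follows that
$$
|\xi_i||\bJ|\le2(d+1)R\kappa+(m-1)\kappa\le\tau .
$$
Thus $|\bxi|\le\delta$, which proves (iii). \qed

\subsection{The mean value estimate}

For a set $\cP$ of pairs $(q,\bk)$ with $q\in\cQ$ and $0<|\bk|\le N_q$, let $f_{\cP}$ be the corresponding part of the sum in Theorem \ref{Mean}. Majorize the indicator of $U$ by a translate of the function $G$ from \S\ref{Weight} and expand the square. This gives
\begin{equation}\label{Energy}
\int_U|f_{\cP}|^2\ll\sum_{\substack{(q,\bk),\,(r,\bl)\in\cP\\|q\lambda(\bk)-r\lambda(\bl)|\le1}}N_q^{-n}N_r^{-n}.
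\end{equation}

We shall use the following reduction twice. Take a class of terms in \eqref{Energy} which is symmetric in the two pairs. Fix $q\in\cQ$, write $N=N_q$, and let $M\ge N$ be a power of two. Let $T(q,M)$ be the number of triples $(r,\bk,\bl)$ with $N_r=M$ which give a term of the class. If
\begin{equation}\label{Goal}
T(q,M)\ll NM^{n-1},
\end{equation}
then by symmetry the class contributes
$$
\ll\sum_{q\in\cQ}N_q^{-n}\sum_{M\ge N_q}\frac{N_q}M\ll\sum_{q\in\cQ}N_q^{-n}.
$$

\subsubsection{Proof of Theorem \ref{Mean} when $d\ge m+2$}
Here $\Sigma(A')<\infty$, $n\ge2m+2$ and $d\ge3$.

\begin{lem}\label{Rank}
Let $d\ge m+2$. For $q\in\cQ$ and $1\le h\le q$ put
$$
Z_q(h):=\#\{\bz\in\Z^n:|\bz|\le2hN_q,\ |\lambda(\bz)|\le h/q\}.
$$
Then $Z_q(h)\ll(hN_q)^m$. If $h\le N_q$, then $Z_q(h)\ll h^m$.
\end{lem}

\begin{proof}
Write $N=N_q$ and $\bz=(\bp,\bj)$. Each $\bj$ admits $O(1)$ vectors $\bp$, which gives the first bound. For the second we may therefore assume that $N$ is large.

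Take any $m+1$ of the counted vectors and form the matrix with rows $(\lambda(\bz),\bj)$. Each of its minors of order $m+1$ uses one of the first $d$ columns, so by \eqref{Adm} it is
$$
\ll(h/q)(hN)^m\le N^{2m+1}/q\le N^{-1/2}.
$$
The matrix with rows $\bz$ is obtained from this one on multiplying by a fixed matrix. By the Cauchy-Binet formula its minors of order $m+1$ are also $O(N^{-1/2})$. They are integers, so they vanish. Hence the counted vectors lie in a subspace of dimension at most $m$.

In the norm $\max\{|\bz|/N,\,q|\lambda(\bz)|\}$ these vectors have length at most $2h$, and by \eqref{Adm} their mutual distances exceed $1$. Packing completes the proof.
\end{proof}

We treat separately the pairs with $|\lambda(\bk)|<\frac12$ and those with $|\lambda(\bk)|\ge\frac12$. Call these two sets $\cP_0$ and $\cP_1$.

\medskip
\emph{The set $\cP_0$.} If $\bk=(\bp,\bj)$ occurs in $\cP_0$, then $\bj\ne\bm0$, the vector $\bp$ is determined by $\bj$, and $|\lambda(\bk)|=\|A'\bj\|$. Let $\cQ_N=\{q\in\cQ:N_q=N\}$. Apply \eqref{Energy} to the pairs with one fixed $\bj$ and with $q\in\cQ_N$. For each $q$ at most $3/\|A'\bj\|$ values of $r$ occur, so the result is $\ll N^{-2n}\#\cQ_N/\|A'\bj\|$. The triangle inequality in $L^2(U)$ and Cauchy's inequality now give
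$$
\int_U|f_{\cP_0}|^2\ll\Bigl(\sum_N(N^{-n}\#\cQ_N)^{1/2}V_N\Bigr)^2\le\sum_{q\in\cQ}N_q^{-n}\sum_NV_N^2,
$$
where $N$ runs over the powers of two and
$$
V_N:=N^{-n/2}\sum_{0<|\bj|\le N}\|A'\bj\|^{-1/2}.
$$
Use Lemma \ref{Sparse}(b) with $\sigma=2m+1$, $u=\frac12$, $H=N$ and the largest $\eta$ allowed by \eqref{Record}. Since $\sigma<n$, we obtain
$$
\sum_NV_N^2\ll\sum_NN^{\sigma-n}\sum_{0<|\bj|\le N}\frac1{|\bj|^\sigma\|A'\bj\|}\ll\Sigma(A')<\infty .
$$

\medskip
\emph{The set $\cP_1$.} We verify \eqref{Goal} for the class of all terms. Given $r$, put $a=r/\gcd(q,r)$ and $b=q/\gcd(q,r)$. The integer solutions $(k,l)$ of an equation $qk-rl=t$ differ by multiples of $(a,b)$. So the number of them with $|k|\le N$ and $|l|\le M$ is at most
\begin{equation}\label{Linear}
1+2\min\{N/a,\,M/b\}.
\end{equation}

Suppose first that $a>N$ or $b>M$, so that \eqref{Linear} is at most $3$. Write $\bk=(\bp,\bj)$ and $\bl=(\bp',\bj')$. When $r,\bj,\bj'$ are given, the condition $|q\lambda(\bk)-r\lambda(\bl)|\le1$ leaves at most three values for each $qp_v-rp'_v$, and hence $O(1)$ choices of $(\bk,\bl)$. It remains to count the triples $(r,\bj,\bj')$ which occur. For each of them pick a solution $(\bk,\bl)$ and an index $v$ such that the $v$-th coordinate of $\lambda(\bl)$ has modulus at least $\frac12$. The data $(v,\bj,\bj',p_v,p'_v)$ determine the $v$-th coordinates of $\lambda(\bk)$ and $\lambda(\bl)$, and so leave at most five values of $r$. This case therefore contributes
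$$
\ll(NM)^{m+1}\le NM^{n-1}.
$$

Now let $a\le N$ and $b\le M$. The pair $(a,b)$ determines $r$. The vector $\bz=b\bk-a\bl$ satisfies
$$
|\bz|\le2\max\{bN,aM\},\qquad|\lambda(\bz)|\le b/q=a/r,
$$
and by \eqref{Linear} each $\bz$ comes from $O(\min\{N/a,M/b\}^n)$ pairs $(\bk,\bl)$.

If $bN\le aM$, there are at most $Z_r(a)$ vectors $\bz$, and $a\le N\le N_r$. By Lemma \ref{Rank} the contribution is
$$
\ll\sum_{a\le N}\frac{aM}N\Bigl(\frac Na\Bigr)^na^m=MN^{n-1}\sum_{a\le N}a^{1-d}\ll NM^{n-1}.
$$
If $bN>aM$, there are at most $Z_q(b)$ vectors $\bz$, and the contribution is
$$
\ll\sum_{b\le\min\{M,q\}}\frac{bN}M\Bigl(\frac Mb\Bigr)^nZ_q(b)
\ll NM^{n-1}\Bigl(\sum_{b\le N}b^{1-d}+N^m\sum_{b>N}b^{1-d}\Bigr).
$$
The last bracket is bounded because $d\ge m+2$. This proves \eqref{Goal}, and with it the theorem in this case. \qed

\subsubsection{Proof of Theorem \ref{Mean} for almost all directions}
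Let $d\ge2$, so that $n\ge3$. Let $W(A')$ be the sum of $(|\bk||\bl|)^{-n}$ over all $q,r\in\N$ and all linearly independent $\bk,\bl\in\Z^n$ with
$$
|\bk|\le|\bl|,\qquad r\ge|\bl|^2,\qquad|\lambda(q\bk-r\bl)|\le1 .
$$
We define
$$
\cE:=\{A'\in\R^{d\times m}:\Sigma(A')=\infty\text{ or }W(A')=\infty\}.
$$

\begin{lem}\label{Null}
The set $\cE$ is null.
\end{lem}

\begin{proof}
By Remark \ref{Threshold} only $W$ needs attention. Restrict $A'$ to a fixed cube in $\R^{d\times m}$. In this proof, constants depend on the cube, and on $A'$ only where indicated.

Let $\bk,\bl$ be independent with $|\bk|\le|\bl|$. As $A'$ varies in $\R^{d\times m}$, the kernel of $\lambda$ on $\R^n$ runs through all complements of $\R^d\times\{\bm0\}$. Since $m+2\le n$, one of them meets $\R\bk+\R\bl$ trivially. So some coordinate of $\lambda(\bk)\wedge\lambda(\bl)$ is a nonzero integer polynomial of degree at most two in the entries of $A'$. Such a polynomial has modulus less than $t$ on a subset of the cube of measure $O(t^{1/2})$. By the Borel-Cantelli lemma, almost every $A'$ satisfies
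$$
|\lambda(\bk)\wedge\lambda(\bl)|\gg_{A'}|\bl|^{-5n}
$$
for all such $\bk,\bl$. Taking the exterior product of $q\lambda(\bk)-r\lambda(\bl)$ with $\lambda(\bk)$ and with $\lambda(\bl)$, we then find $q,r\ll_{A'}|\bl|^{5n+1}$ in every term of $W(A')$. Apart from finitely many terms, the vector $\bz=q\bk-r\bl$ thus has $|\bz|\le|\bl|^{6n}$. It suffices to show that the sum $W^*$ of the terms with this property is integrable over the cube.

For a nonzero integer vector $\bz=(\bp,\bj)$, the set of $A'$ with $|\lambda(\bz)|\le1$ has measure $O(|\bz|^{-d})$. Indeed, if it is nonempty and $|\bz|\ge2$, then $|\bj|\gg|\bz|$, and each of the $d$ rows of $A'$ is confined to a slab of width $O(1/|\bj|)$.

For fixed $\bk,\bl$ the vector $\bz$ determines $(q,r)$. Moreover
$$
|\bz||\bk|\gg|\bz\wedge\bk|=r|\bl\wedge\bk|\ge|\bl|^2,
$$
so that $|\bz|\gg|\bl|$. For $Y\gg|\bl|$ the lattice $\Z\bk+\Z\bl$ has $O(Y^2/|\bk\wedge\bl|)$ points of norm at most $Y$. As $d\ge2$, a dyadic summation over $\bz$ yields
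$$
\int W^*\,dA'\ll\sum_{\substack{|\bk|\le|\bl|\\\bk\wedge\bl\ne0}}\frac{\log2|\bl|}{|\bk|^n|\bl|^n\,|\bk\wedge\bl|}.
$$
Consider the range $M\le|\bl|<2M$. For fixed $\bk$, the vectors $\bl$ with $|\bk\wedge\bl|\le M^{1/2}$ lie within $O(M^{1/2})$ of the line $\R\bk$, so there are $O(M^{(n+1)/2})$ of them. Hence this range contributes $O(M^{-1/2}\log^22M)$, and the series converges.
\end{proof}

Let $A'\notin\cE$, and apply \eqref{Energy} to the set of all pairs. We have $N_q\ge|\bk|$, $N_r\ge|\bl|$ and $r\ge N_r^2$. So by symmetry the terms with $\bk,\bl$ independent contribute at most $2W(A')\ll1$.

For the other terms we verify \eqref{Goal}. Write $\bk=a\bz$ and $\bl=b\bz$ with $\bz\in\Z^n\setminus\{\bm0\}$ and integers $a\ge1$, $b\ne0$. The condition in \eqref{Energy} becomes $|qa-rb|\,|\lambda(\bz)|\le1$.

If $qa=rb$, then $(a,b)$ determines $r$. Since $n\ge3$, the number of these triples is
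$$
\ll\sum_{a\le N}\sum_{b\le M}\min\{N/a,\,M/b\}^n\ll MN^{n-1}\sum_{a\le N}a^{1-n}\ll MN^{n-1}.
$$
If $qa\ne rb$, then $|\lambda(\bz)|\le1$. For each $\bz$ there are $O(NM/|\bz|^2)$ pairs $(a,b)$, and then at most $3/|\lambda(\bz)|$ values of $r$. The number of these triples is
$$
\ll NM\sum_{\substack{0<|\bz|\le N\\|\lambda(\bz)|\le1}}\frac{N^{n-2}}{|\bz|^n|\lambda(\bz)|}\ll MN^{n-1}\bigl(1+\Sigma(A')\bigr).
$$
Since $MN^{n-1}\le NM^{n-1}$, this proves \eqref{Goal} and completes the proof of Theorem \ref{Mean}. \qed

\section{Approximation on affine subspaces without monotonicity}

\subsection{The convergence aspect}

\subsubsection{Proof of Theorem \ref{Jarnik}(a)}
Let $t\ge1$. A vector $\bj\ne\bm0$ is counted by $D(t/\psi(q),t/q)$ only if $\psi(q)\le t/|\bj|$ and $q\le t/\|A'\bj\|$. Changing the order of summation, we see that every function $\psi$ satisfies
\begin{equation}\label{Excess}
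\sum_{q:\,\psi(q)>0}\psi(q)^{m+s}q^{d-s}\Bigl(D\Bigl(\frac t{\psi(q)},\frac tq\Bigr)-1\Bigr)\le t^{n+1}\Sigma_s(A').
\end{equation}

Now assume \eqref{JSum}. We may suppose that $\psi\le1$ and that $\btheta_q=(\btheta_q',\btheta_q'')\in[0,1)^d\times[0,1)^m$. Fix $R\ge1$. If $|\bx|\le R$ and $\|q\by(\bx)-\btheta_q\|<\psi(q)$, then some $\ba\in\Z^d$ with $|\ba|\le3Rq$ satisfies
$$
|q\bx-\ba-\btheta_q'|<\psi(q),\qquad\|\ba A'+q\bbeta+\btheta_q'A'-\btheta_q''\|\le(1+d|A'|)\psi(q).
$$
By Theorem \ref{Upper}, these $\bx$ are covered by $O_R\bigl(\psi(q)^mq^dD(1/\psi(q),1/q)\bigr)$ balls of radius $\psi(q)/q$. By \eqref{JSum} and \eqref{Excess}, the sum of the $s$-th powers of the radii over all $q$ is finite. Hence the set of points lying in infinitely many of these balls is $\cH^s$-null. Since $R$ is arbitrary and $\bx\mapsto\by(\bx)$ is bi-Lipschitz, the result follows. \qed

\subsubsection{Proof of Theorem \ref{Jarnik}(b)}
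Put
$$
u=d+1-s\ge1,\qquad\omega_s=\frac{m+s}u,\qquad\gamma=\frac{m(d-s)}s .
$$
The assumption $s>\frac{dm}{m+1}$ gives both $\omega_s>m$ and $\gamma<1$. Fix $\sigma$ with $m<\sigma<\omega_s$. We begin by choosing the scales at which Theorem \ref{Thin} will be used.

\begin{lem}\label{Scales}
There are nonzero $\bj_i\in\Z^m$ and positive $\eta_i\ge\|A'\bj_i\|$, for $i\in\N$, such that with $H_i=|\bj_i|$ and $w_i=(H_i^{\omega_s}\eta_i)^{-u}$ we have
$$
H_i^m\eta_i\to0,\qquad w_i\to0,\qquad\sum_iw_i=\infty,
$$
and one of the following holds:
\begin{enumerate}[(a)]
\item $H_{i+1}^m\eta_{i+1}=o\bigl((\eta_i/H_i)^s\bigr)$;
\item for each $i$ we have $H_{i+2}\ge2H_i$ and $\eta_{i+1}\le\eta_i$, and $(H_i,\eta_i)$ satisfies \eqref{Record}.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that for some $C>0$ we have $|\bj|^{\omega_s}\|A'\bj\|\le C$ infinitely often. Choose the $\bj_i$ among these vectors and put $\eta_i=Ci^{1/u}H_i^{-\omega_s}$, so that $w_i=C^{-u}/i$. Since $\omega_s>m$, the other requirements, including (a), hold if $H_i$ grows fast enough.

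Otherwise $|\bj|^{\omega_s}\|A'\bj\|\to\infty$. Considering multiples, we see that $\|A'\bj\|\ne0$ for $\bj\ne\bm0$. For $\ell\ge0$ let $\phi_\ell$ be the minimum of $|\bj|^\sigma\|A'\bj\|$ over $0<|\bj|\le2^\ell$. Let it be attained at $\bv_\ell$, where we take $\bv_\ell=\bv_{\ell-1}$ whenever possible. Let $\bj_1,\bj_2,\dots$ be the distinct vectors among the $\bv_\ell$, in order, and put $\eta_i=\|A'\bj_i\|$. Lemma \ref{Sparse}(b), with $H=2^\ell$ and $\eta=2^{-\ell\sigma}\phi_\ell$, gives
$$
\Sigma_s(A')\ll\sum_{\ell\ge0}\bigl(2^{\ell(\omega_s-\sigma)}\phi_\ell\bigr)^{-u}\ll\sum_iw_i .
$$
The last step holds because $\bv_\ell=\bj_i$ implies $2^\ell\ge H_i$ and $\phi_\ell=H_i^\sigma\eta_i$. So the sequence is infinite and $\sum w_i=\infty$, while $w_i\to0$ by our assumption.

If $\bv_\ell\ne\bv_{\ell-1}$, then $2^{\ell-1}<|\bv_\ell|\le2^\ell$. Thus the $H_i$ increase and $H_{i+2}\ge2H_i$. As $H_i^\sigma\eta_i$ decreases, so does $\eta_i$, and $H_i^m\eta_i\to0$. Finally \eqref{Record} holds by minimality.
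\end{proof}

The next lemma covers a fixed proportion of any ball at an arbitrarily small cost. Its overlap estimate is of the kind used for ubiquitous systems \cite{BDV06}.

\begin{lem}\label{Block}
Let $B\subset\R^d$ be a ball and let $0<\eps<1$. There are a finitely supported function $\psi$ and a finite family of balls $B(\ba/q,t)$ with radii $t\le\eps$ such that
\begin{enumerate}[(i)]
\item $\|q\by(\bx)\|<\psi(q)$ on each ball $B(\ba/q,t)$ of the family;
\item the enlarged balls $B(\ba/q,t^{s/d})$ cover a subset of $B$ of measure at least $3^{-2d-3}\mu(B)$;
\item $\sum_q\psi(q)^{m+s}q^{d-s}\ll\eps^{1-\gamma}$, with a constant independent of $B$ and $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Until Step 3, implied constants may depend on $B$ and $\eps$. Choose $R\ge1$ with $B\subseteq[-R,R]^d$. For large $i$, Theorem \ref{Thin} applied to $(\bj_i,\eta_i)$ provides $Q_i,\delta_i,\rho_i,S_i$, and $\rho_i\to0$. The \emph{balls of level $i$} are those balls $B(\ba/q,\rho_i/q)$ which meet $B$ and for which $q\in S_i$ and $\|q\bbeta+\ba A'\|\le\delta_i$. They cover $B$. Put
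$$
\alpha_i:=\delta_i^sQ_i^{d-s}\rho_i^{-d}\asymp w_i,
$$
and take $i$ so large that $\alpha_i\le1$ and $\rho_i\le\eps$. The \emph{core} of a ball of level $i$ is the concentric ball with $\alpha_i$ times its measure. Its radius is
\begin{equation}\label{Core}
\alpha_i^{1/d}\,\frac{\rho_i}q=\frac{Q_i}q\Bigl(\frac{\delta_i}{Q_i}\Bigr)^{s/d}\asymp\frac{Q_i}q\Bigl(\frac{\eta_i}{H_i}\Bigr)^{s/d}.
\end{equation}

\emph{Step 1: separating the levels.} We find a set $I$ of indices with $\sum_{i\in I}\alpha_i=\infty$, and discard some balls, so that two properties hold. The remaining balls of each level in $I$ cover at least half of $B$ in measure. Moreover, for consecutive $i<i'$ in $I$, every core of level $i'$ has at most half the radius of every core of level $i$.

In case (a) of Lemma \ref{Scales} we discard nothing and let $I$ consist of all large $i$. This works by \eqref{Core}, because $\rho_{i+1}=o((\eta_i/H_i)^{s/d})$.

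In case (b) we discard the balls with $q\le\vartheta Q_i$, where $0<\vartheta<1$. For these $q$ we have $1/q\ge\eta_i$. By Theorem \ref{Upper} and Lemma \ref{Sparse}(a), the total measure of the discarded balls is
$$
\ll\delta_i^m\rho_i^d\sum_{q\le\vartheta Q_i}D(\delta_i^{-1},q^{-1})\ll\frac1{Q_i}\sum_{q\le\vartheta Q_i}\Bigl(\frac{Q_i}q\Bigr)^{m/\sigma}\ll\vartheta^{1-m/\sigma}.
$$
Fix $\vartheta$, independently of $i$, so that this measure is at most $\mu(B)/2$. The remaining cores have radii $\asymp(\eta_i/H_i)^{s/d}$, and $\eta_{i+2}/H_{i+2}\le\frac12\eta_i/H_i$. So we may let $I$ consist of the large members of a residue class modulo a large even integer, choosing a class on which $\sum\alpha_i$ diverges.

\emph{Step 2: the measure of the cores.} Discard also the balls not contained in $B$. Since $\rho_i\to0$, for large $i\in I$ the rest still cover a third of $B$. By Vitali's covering lemma we may keep a disjoint subfamily of total measure at least $3^{-d-1}\mu(B)$. The union $E_i$ of its cores satisfies
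$$
\mu(E_i)\ge3^{-d-1}\alpha_i\,\mu(B).
$$

Let $i'$ be the $h$-th successor of $i$ in $I$, and let $C$ be a core of level $i$, with radius $r$. Consider the balls of level $i'$ whose cores meet $C$. Those of radius at most $r$ lie in the concentric ball $3C$, so their cores have total measure at most $3^d\alpha_{i'}\mu(C)$. The others have centers within $2r$ of the center of $C$, and the balls of radius $r$ about these centers are disjoint and lie in $3C$. So there are at most $3^d$ of them, and each has a core of measure at most $2^{-h}\mu(C)$. Summing over $C$, we get
$$
\mu(E_i\cap E_{i'})\le3^d(\alpha_{i'}+2^{-h})\,\mu(E_i).
$$
Choose a finite set $I_0\subset I$ of large indices with $1\le\sum_{i\in I_0}\alpha_i\le2$. Then
$$
\sum_{i,i'\in I_0}\mu(E_i\cap E_{i'})\le3^{d+2}\sum_{i\in I_0}\mu(E_i),
$$
and the Cauchy-Schwarz inequality gives
$$
\mu\Bigl(\bigcup_{i\in I_0}E_i\Bigr)\ge3^{-d-2}\sum_{i\in I_0}\mu(E_i)\ge3^{-2d-3}\mu(B).
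$$

\emph{Step 3: the function $\psi$.} To each remaining ball $B(\ba/q,\rho_i/q)$ with $i\in I_0$ attach the ball $B(\ba/q,t)$, where
$$
qt=\delta_i(Q_i/q)^{(d-s)/s}\ge\delta_i .
$$
Then $t^{s/d}$ is the radius \eqref{Core} of the core. This gives (ii), and also $t\le\eps$. Put
$$
\psi_i(q)=(2+d|A'|)\,\delta_i(Q_i/q)^{(d-s)/s}\qquad(q\in S_i),
$$
let $\psi_i$ vanish elsewhere, and let $\psi=\max_{i\in I_0}\psi_i$. For $\bx\in B(\ba/q,t)$ we have $|q\bx-\ba|\le qt$ and $\|q(\bbeta+\bx A')\|\le\delta_i+d|A'|qt$, which gives (i). Finally, since $0\le\gamma<1$, Theorem \ref{Thin}(ii) yields
\begin{align*}
\sum_q\psi_i(q)^{m+s}q^{d-s}&\ll\alpha_i\,\delta_i^m\rho_i^d\sum_{q\in S_i}(Q_i/q)^\gamma\\
&\ll\alpha_i\,(Q_i\delta_i^m\rho_i^d)^\gamma\bigl((\#S_i)\,\delta_i^m\rho_i^d\bigr)^{1-\gamma}\le\alpha_i\,\eps^{1-\gamma},
\end{align*}
with constants depending only on $n,A,s$. Summing over $i\in I_0$ proves (iii).
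\end{proof}

We also need the mass transference principle of Beresnevich and Velani.

\begin{lem}[{\cite[Theorem 2]{BV06}}]\label{MTP}
Let $0<s\le d$, and let $B(\bx_i,t_i)$ be balls in $\R^d$ with $t_i\to0$. If $\limsup B(\bx_i,t_i^{s/d})$ has full Lebesgue measure, then $\cH^s(B\cap\limsup B(\bx_i,t_i))=\cH^s(B)$ for every ball $B$.
\end{lem}

Let $B_1,B_2,\dots$ list the balls with rational centers and radii, each infinitely often. Apply Lemma \ref{Block} to $B_\ell$ with $\eps^{1-\gamma}=2^{-\ell}$, and call the resulting function $\psi^{(\ell)}$. By (iii), the function $\psi=\sup_\ell\psi^{(\ell)}$ satisfies \eqref{JSum}, and $\max_q\psi^{(\ell)}(q)\to0$.

Arrange all the resulting balls $B(\ba/q,t)$ in one sequence. Their radii tend to $0$. By (ii), the limsup set of the enlarged balls occupies a proportion at least $3^{-2d-3}$ of every $B_\ell$, so it is full by the Lebesgue density theorem. By Lemma \ref{MTP}, the limsup set $\Lambda$ of the original balls has $\cH^s(\Lambda\cap B)=\cH^s(B)$ for every ball $B$.

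If $\bx\in\Lambda$, then for infinitely many $\ell$ there is a $q$ with $\|q\by(\bx)\|<\psi^{(\ell)}(q)$. Either infinitely many distinct $q$ occur, and then $\by(\bx)\in\cS_n(\psi)$, or $\by(\bx)$ is rational. The rational points form a countable set, so the proof is complete. \qed

\subsubsection{Proof of Theorem \ref{Extremal}}
Let $\omega(A')\le n$. If $\nu(\cQ)=1$, then $\cL$ is $\cQ$-extremal by \eqref{HuangExtremal}, because $\omega(A)\le\omega(A')$. If $\nu(\cQ)<1$, we use the case $s=d$ of \cite[Theorem 2.8]{Hua24}. It states that $\cS_n(\psi)\cap\cL$ is null whenever $\nu(\cQ)\,\omega(A')<n$ and $\psi$ is supported on $\cQ$ with $\sum\psi(q)^n<\infty$. Apply it with $\psi(q)=q^{-\tau}$ on $\cQ$.

Conversely let $\omega(A')>n$. If $\omega(A)>n$, then $\cL$ is not $\N$-extremal. So assume that $\omega(A)\le n$, in which case $\cL$ is extremal. For some $c>0$ there is a sequence of vectors $\bj$, whose norms $H$ at least double at each step, with $\|A'\bj\|\le H^{-n-2c}$. Put $Q=H^{n+c}$, and fix $\eps>0$ so small that
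$$
2\eps(n+c)<\frac cn,\qquad1-2\eps>n\Bigl(2\eps+\frac1{n+c}\Bigr).
$$
Let $S_{\bj}=\{q\le Q:\|q\,\bj\cdot\bbeta\|\le Q^{-2\eps}\}$, and take $r\le Q^{2\eps}$ from Lemma \ref{Vino}. If $\|r\,\bj\cdot\bbeta\|\le Q^{2\eps-1}$, then
$$
\|A(r\bj)\|\le Q^{2\eps-1},\qquad H\le|r\bj|\le Q^{2\eps+1/(n+c)} .
$$
For large $H$ this contradicts $\omega(A)\le n$. After omitting finitely many $\bj$ we therefore have $\#S_{\bj}\le9Q^{1-2\eps}$. Let $\cQ$ be the union of the sets $S_{\bj}\cap[Q^{1-\eps},Q]$. Then
$$
\sum_{q\in\cQ}q^{-(1-\eps)}\le9\sum_{\bj}Q^{-\eps^2}<\infty .
$$

Fix $\bx\in\R^d$. For each $\bj$, Dirichlet's theorem gives $q\le Q$ with $\|q\by(\bx)\|\le Q^{-1/n}$. Choose $\bk=(\bp,\bj)$ with $|\lambda(\bk)|=\|A'\bj\|$, so that $|\bk|\ll H$. By \eqref{Phase},
$$
\|q\,\bj\cdot\bbeta\|\ll_{\bx}HQ^{-1/n}+QH^{-n-2c}\ll H^{-c/n}.
$$
Thus $q\in S_{\bj}$ for large $H$. Since $\cL$ is extremal, for almost every $\bx$ we also have $q\ge Q^{1-\eps}$ for large $H$. Hence almost every $\by\in\cL$ satisfies $\|q\by\|\le q^{-1/n}$ for infinitely many $q\in\cQ$. As $\nu(\cQ)\le1-\eps$, the subspace $\cL$ is not $\cQ$-extremal. \qed

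\subsection{The divergence aspect}

\subsubsection{Proof of Theorem \ref{Asymp}}
Write $\Psi(X)=\sum_{q\le X}(2\psi(q))^n$, and ignore the $q$ with $\psi(q)=0$. Fix a large number $K$, and let $N_q$ be the power of two with $K/\psi(q)\le N_q<2K/\psi(q)$.

We first dispose of the $q\ge2$ for which $(q,N_q)$ is not admissible. If the first condition in \eqref{Adm} fails, then $\psi(q)<2Kq^{-1/(n-1/2)}$. If the second fails for $\bk=(\bp,\bj)$, then $\bj\ne\bm0$, and so $D(2K/\psi(q),2K/q)\ge2$. In view of \eqref{Excess} with $s=d$, the sum of $\psi(q)^n$ over all inadmissible $q$ is finite. By Theorem \ref{Jarnik}(a) these $q$ give only finitely many solutions for almost every $\by\in\cL$. We may thus restrict attention to admissible $q$.

Let $\chi_v$ be the indicator of the arc $\|t-\theta_{q,v}\|<\psi(q)$, where $\theta_{q,v}$ is the $v$-th coordinate of $\btheta_q$. Selberg's construction \cite[Chapter 1]{Mon94} provides trigonometric polynomials $P_v^-\le\chi_v\le P_v^+$ of degree at most $N_q$, with means $2\psi(q)\pm1/(N_q+1)$. Regard them as functions of the $v$-th coordinate on $\R^n/\Z^n$, and put
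$$
F_q^+=\prod_{v=1}^nP_v^+,\qquad F_q^-=F_q^+-\sum_{v=1}^n(P_v^+-P_v^-)\prod_{v'\ne v}P_{v'}^+ .
$$
Telescoping shows that $F_q^-\le\prod_v\chi_v\le F_q^+$, and we have $\int(F_q^+-F_q^-)\ll\psi(q)^n/K$. So $F_q^\pm$ has mean $(1+O(1/K))(2\psi(q))^n$, and all its Fourier coefficients are $O_K(N_q^{-n})$.

Let $\Delta^\pm(X,\bx)$ be the sum of $F_q^\pm(q\by(\bx))-\int F_q^\pm$ over the admissible $q\le X$. By \eqref{Phase} and Theorem \ref{Mean}, for every unit cube $U$,
$$
\int_U|\Delta^\pm(X,\bx)|^2d\bx\ll_K1+\Psi(X).
$$
Let $X_i$ be the least integer with $\Psi(X_i)\ge i^2$, so that $\Psi(X_i)\le i^2+1$. Then $\sum_i|\Delta^\pm(X_i,\bx)/\Psi(X_i)|^2$ is integrable over $U$. Hence $\Delta^\pm(X_i,\bx)=o(\Psi(X_i))$ for almost every $\bx$.

For almost every $\bx$ and all large $i$, the counting function at $X_i$ is therefore $(1+O(1/K))\Psi(X_i)$. The counting function is non-decreasing and $\Psi(X_{i+1})\sim\Psi(X_i)$, so the same estimate holds for all large $X$. Letting $K\to\infty$ through the integers completes the proof. \qed

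\subsubsection{Proof of Theorem \ref{Lines}}
The example of Duffin and Schaeffer \cite{DS41} uses the denominators $Z/k$ for divisors $k$ of an integer $Z$, with $\psi(Z/k)$ proportional to $1/k$. We replace the divisors by the real numbers $\lambda(\bk)$, and the harmonic series by the divergent series $\sum_{\bk\in\Z^n\setminus\{\bm0\}}|\bk|^{-n}$.

By hypothesis $\lambda:\Z^n\to\R$ is injective. We define $\psi$ in stages $\ell=1,2,\dots$. At stage $\ell$ put $\eps=2^{-\ell}$, and choose a finite set $\mathcal K\subset\Z^n$ on which $\lambda>0$ and for which
$$
\sum_{\bk\in\mathcal K}(\eps/|\bk|)^n\ge1 .
$$
Given $\zeta>0$, Dirichlet's theorem provides arbitrarily large integers $Z$ such that
$$
\|Z/\lambda(\bk)\|<\zeta,\qquad\|Z(\bj\cdot\bbeta)/\lambda(\bk)\|<\zeta\qquad\text{for all }\bk=(\bp,\bj)\in\mathcal K .
$$
Let $q_{\bk}$ be the integer nearest to $Z/\lambda(\bk)$. By \eqref{Phase},
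$$
q_{\bk}\,\bk\cdot\by(x)=Zx+\frac{Z(\bj\cdot\bbeta)}{\lambda(\bk)}+\Bigl(q_{\bk}-\frac Z{\lambda(\bk)}\Bigr)\bk\cdot\by(x).
$$
So if $\zeta$ is small enough in terms of $\ell$, $\mathcal K$ and $A$, then
\begin{equation}\label{Common}
\|q_{\bk}\,\bk\cdot\by(x)-Zx\|\le\eps\qquad(\bk\in\mathcal K,\ |x|\le\ell).
\end{equation}
Take $Z$ so large that the $q_{\bk}$ are positive, distinct, and larger than all denominators used at earlier stages. Put $\psi(q_{\bk})=\eps/|\bk|$. Let $\psi$ vanish at the integers used at no stage. Each stage contributes at least $1$ to $\sum\psi(q)^n$, so this series diverges.

Suppose that $|x|\le\ell$ and that $\|q_{\bk}\by(x)\|<\psi(q_{\bk})$ for some $\bk$ of stage $\ell$. Then $\|q_{\bk}\,\bk\cdot\by(x)\|\le n\eps$, and \eqref{Common} gives $\|Zx\|\le(n+1)\eps$. This last condition does not involve $\bk$, and it defines a subset of $[-\ell,\ell]$ of measure at most $4(n+1)\ell\,2^{-\ell}$. These measures have a finite sum. By the Borel-Cantelli lemma, almost every $x$ has solutions at only finitely many stages, and each stage has finitely many denominators. \qed

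\section{Further questions}

We end with the cases that our results leave open.

\begin{prob}\label{Gap}
Let $2\le d\le m+1$. Is $\cL$ of strong Khintchine type whenever $\Sigma(A')<\infty$? The condition is necessary by Theorem \ref{Conv}, and the answer is affirmative for almost all $A'$ by Theorem \ref{Main}(b). The first open case is that of planes in $\R^3$, for instance the product of $\R$ with a planar line of badly approximable slope.
\end{prob}

\begin{prob}
Find the exact criterion in Theorem \ref{Jarnik} when $s\le\frac{dm}{m+1}$. By Remark \ref{SmallS} it is not always the convergence of $\Sigma_s(A')$.
\end{prob}

\begin{prob}
Find a series which decides the measure of $\cS_n(\psi)\cap\cL$ for arbitrary $\psi$ when $\cL$ is a typical line. By Theorem \ref{Lines} it cannot be $\sum\psi(q)^n$.
\end{prob}

\end{document}
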